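\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\newcommand{\adeg}{\widehat{\deg}\,}
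\newcommand{\dia}[1]{\langle #1\rangle}

\begin{document}

\title[Small division fields and complex multiplication]{Small division fields of elliptic curves and complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, among elliptic curves with integral $j$-invariant over arbitrary number fields, the smallest division fields are those of curves with complex multiplication, in the following sense. There is an absolute constant $c>0$ such that the $N$-division field always has degree at least $c\,\varphi(N)^2$ over $\Q$, and has degree at least $cN^2$ unless the curve has CM. More generally, let $E$ be a non-CM curve over a field of degree $d$, and suppose that $j(E)$ has $s$ poles. Then a rational torsion subgroup whose exponent is at most the $0.7$-th power of its order has $O(d+s)$ elements. For such subgroups, this extends the sharp $d\log\log d$ bound of Clark and Pollack, with the same limit superior, from CM curves to all curves with integral $j$-invariant. The main step is a bound for the index of the mod $N$ Galois image of a non-CM curve that is linear in $d$.
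\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $F$ of degree $d$, and let $N\geq 1$. We write $G_{E,N}\subseteq \GL(2,\Z/N\Z)$ for the image of $\Gal(\overline F/F)$ acting on $E[N]$, so that $[F(E[N]):\Q]=d\cdot\#G_{E,N}$. When $E$ has complex multiplication (CM) by an order $\OO$, these groups are known. For $F=\Q(j(E))$ and $N\geq 3$, the group $G_{E,N}$ has index dividing $\#\OO^\times$ in an extension of $\Z/2\Z$ by $(\OO/N\OO)^\times$, and Lozano-Robledo \cite{LR} has classified the $p$-adic images up to conjugation (see also Bourdon and Clark \cite{BC}). So a CM curve has $N$-division fields of degree roughly $N^2$. For a fixed curve without CM, Serre's theorem \cite{Serre} gives degree roughly $N^4$.

One expects the CM curves to remain extremal when $E$, $F$ and $N$ all vary. This expectation is usually phrased in terms of torsion (see \cite{HS}, \cite{CCS}, \cite{CP1}). Clark and Pollack \cite{CP1}, \cite{CP2} proved that the largest order $T_{\mathrm{CM}}(d)$ of the torsion subgroup of a CM curve in degree $d$ satisfies
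\begin{equation}\label{eq-CP}
\limsup_{d\to\infty}\frac{T_{\mathrm{CM}}(d)}{d\log\log d}=\frac{e^\gamma\pi}{\sqrt3}.
\end{equation}
For all curves, the bounds of Merel \cite{Merel} and Parent \cite{Parent} are exponential in $d$. For curves with integral $j$-invariant, Hindry and Silverman \cite{HS} obtained $O(d\log d)$, and transcendence methods give the same bound for curves of bounded height \cite{Masser}. Both results give $[F(E[N]):\Q]\gg N^2/\log N$, which is too weak to separate the CM curves from the others. Much more is known when $j(E)\in\Q$ (see \cite{Bourdon}). A proof of Serre's uniformity conjecture has also been announced by Alp\"oge (see \cite[\S1.4]{Turcas}), but it concerns primes larger than a constant times $d^4$, whereas the levels that matter here have size about $\sqrt d$.

Our first result makes the separation. Throughout, $s$ denotes the number of finite places of $F$ at which $j(E)$ is not integral.

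\begin{theorem}\label{thm-division}
There is an absolute constant $c>0$ with the following properties, for every number field $F$ of degree $d$, every elliptic curve $E/F$, and every $N\geq1$.
\begin{enumerate}
\item If $E$ does not have CM, then $\#G_{E,N}\geq cN^2/(d+s)$.
\item Suppose that $j(E)$ is an algebraic integer. Then $[F(E[N]):\Q]\geq c\,\varphi(N)^2$. If moreover $[F(E[N]):\Q]<cN^2$, then $E$ has CM.
\end{enumerate}
\end{theorem}

Part (2) is a converse to the description of the CM images. Its first bound is sharp up to the constant, and every CM curve satisfies its second inequality for infinitely many $N$. Indeed, if $N$ is the product of the primes up to $x$ that split in the CM order, then $\#G_{E,N}\leq 2\varphi(N)^2$, and $\varphi(N)/N\to0$ as $x\to\infty$.

Theorem \ref{thm-division} comes from a bound for torsion subgroups that are far from cyclic.

\begin{theorem}\label{thm-torsion}
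For each $\theta<1/\sqrt2$ there is a constant $C_\theta$ with the following property. Let $E/F$ be an elliptic curve without CM, and let $\Gamma\subseteq E(F)$ be a finite subgroup of exponent at most $(\#\Gamma)^\theta$. Then
$$\#\Gamma\leq C_\theta\,(d+s).$$
\end{theorem}

So for these groups, and for integral $j$-invariants, the factor $\log\log d$ in \eqref{eq-CP} is caused by complex multiplication alone.

\begin{cor}\label{cor-limsup}
Fix $\theta$ with $1/2<\theta<1/\sqrt2$. Let $T_\theta(d)$ be the largest order of a finite group $\Gamma\subseteq E(F)$ of exponent at most $(\#\Gamma)^\theta$, where $[F:\Q]=d$ and $j(E)$ is an algebraic integer. Then
$$\limsup_{d\to\infty}\frac{T_\theta(d)}{d\log\log d}=\frac{e^\gamma\pi}{\sqrt3}.$$
\end{cor}

Most of the paper is devoted to the next theorem, which has no hypothesis on the reduction of $E$. We write $h(E)$ for the absolute logarithmic Weil height of $j(E)$.

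\begin{theorem}\label{thm-index}
There is an absolute constant $\kappa$, and for each $\varepsilon>0$ there is a constant $C_\varepsilon$, such that
$$[\GL(2,\Z/N\Z):G_{E,N}]\leq C_\varepsilon\, d\, e^{\kappa h(E)}N^{\sqrt2+\varepsilon}$$
for every elliptic curve $E/F$ without CM and every $N\geq 1$.
\end{theorem}

For non-CM curves of bounded height this gives $[F(E[N]):\Q]\gg N^{2.58}$, uniformly in $F$. Read in the other direction, it says that a non-CM curve whose $N$-division field has degree at most $N^2$ has $h(E)\gg\log N$ once $N$ is large. That is exactly the height needed to cancel the logarithm in the argument of Hindry and Silverman. All of our constants are effective.

\begin{remark}
These results fall short of the expected bound $\#E(F)_{\mathrm{tors}}=O(d\log\log d)$ for all curves in two ways. We do not remove the term $s$. We also obtain nothing new for cyclic groups, where our method would need an exponent smaller than $1$ in place of $\sqrt2$ in Theorem \ref{thm-index}.
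\end{remark}

To prove Theorem \ref{thm-index} we regard $E$ as a closed point of small degree on the modular curve $X(N)$. By the Eichler--Shimura congruence, this point meets its $\ell$-th Hecke translate modulo $\ell$. If $h(E)$ is small, these intersections give a suitable combination of Hecke translates a larger self-intersection than the Hodge index theorem allows.

Several of the ingredients have a history. Frobenius congruences were used to bound heights from below by Dobrowolski \cite{Dob}, and our weights are modelled on Soundararajan's resonance method \cite{Sound}. Green functions supported on discs are combined with the Hodge index theorem in work of Bost \cite{Bost}. Points of small height on modular curves were studied with Arakelov theory by Michel and Ullmo \cite{MU}. Playing a lower bound for the height against an upper bound that comes from the cusps is the strategy of Bilu and Parent \cite{BiPa}.

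\subsection{Structure of the paper}
Section \ref{sec-prelims} collects the facts that we need about heights and modular curves. In Section \ref{sec-primes} we bound two sets of primes at which the congruences are less useful. This is the only place where the absence of CM is used. In Section \ref{sec-pairing} we define and estimate an intersection pairing on $X(N)$. Theorem \ref{thm-index} is proved in Section \ref{sec-index}. Theorems \ref{thm-torsion} and \ref{thm-division} and Corollary \ref{cor-limsup} are deduced in Section \ref{sec-torsion}.

\section{Preliminaries}\label{sec-prelims}

The letters $\ell$ and $p$ denote primes, and $\sigma(k)$ is the sum of the divisors of $k$. Implied constants are absolute unless a subscript indicates otherwise. Isogenies and complex multiplication are understood over $\Qb$. We write $\hF(E)$ for the stable Faltings height, defined with the norm $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$.

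\begin{theorem}\label{thm-heights}
Let $E$ and $E'$ be elliptic curves over a number field of degree $\delta$.
\begin{enumerate}
\item {\rm(\cite[Prop.~2.1]{SilH})} We have $-O(1)\leq h(E)-12\hF(E)\leq 6\log(1+h(E))+O(1)$.
\item {\rm(\cite[Lemma 5]{Fal83})} For a finite subgroup $C$ of $E(\Qb)$ we have $\hF(E/C)\leq \hF(E)+\frac12\log\#C$.
\item {\rm(\cite[Th\'eor\`eme 1.4]{GR})} If $E$ and $E'$ are isogenous, then some isogeny between them has degree $O\big(\delta^2(1+h(E)+\log\delta)^2\big)$.
\end{enumerate}
\end{theorem}

Part (1) gives $h(E)\leq 13\hF(E)+O(1)$. Applying this to $E/C$ and using (2), we get
\begin{equation}\label{eq-isog}
h(E/C)\leq \tfrac{13}{2}\log\#C+O(1+h(E)).
\end{equation}
We shall also use Mertens' estimate $\sum_{\ell\leq y}(\log\ell)/\ell=\log y+O(1)$. By splitting at $\ell=B$, it shows that for any set of primes $\Sigma$ and any $B\geq 1$,
\begin{equation}\label{eq-few}
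\sum_{\ell\in\Sigma}\log\ell\leq B\quad\Longrightarrow\quad\sum_{\ell\in\Sigma}\frac{\log \ell}{\ell}\leq\log B+O(1).
\end{equation}

Let $N$ be a multiple of $12$. Let $Y/\Q$ be the moduli scheme of pairs $(E,\alpha)$, where $\alpha\colon(\Z/N\Z)^2\to E[N]$ is an isomorphism, and let $X$ be its smooth compactification. This is an irreducible curve with field of constants $\Q(\zeta_N)$. We always regard it as a scheme over $\Q$, and we take degrees of divisors over $\Q$. The map $j\colon X\to\PP^1_\Q$ has degree
$$m=\tfrac12\#\GL(2,\Z/N\Z).$$
Let $\cX$ be the normalization of $\PP^1_\Z$ in $X$. It is regular, and it is smooth over $\Z[1/N]$ (\cite[Chapters 4, 5 and 10]{KM}).

The group $U=(\Z/N\Z)^\times$ acts on $\cX$ by $\dia u(E,\alpha)=(E,u\alpha)$. For $\ell\nmid N$, the Hecke correspondence is
$$T_\ell(E,\alpha)=\sum_{\#C=\ell}(E/C,\ \alpha\bmod C).$$
These operators commute with each other and with $U$. The transpose of $T_\ell$ is $T_\ell^t=\dia\ell^{-1}T_\ell$. For squarefree $k$ prime to $N$ we put $T_k=\prod_{\ell\mid k}T_\ell$.

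\begin{defn}
Let $\ell\geq5$, and let $v$ be the valuation on $\Qb_\ell$ with $v(\ell)=1$. An elliptic curve over $\Qb_\ell$ is \emph{too supersingular} if it has good reduction and its Hasse invariant has valuation at least $\ell/(\ell+1)$.
\end{defn}

Every other curve over $\Qb_\ell$ has a canonical subgroup of order $\ell$, whose formation commutes with $\Gal(\Qb_\ell/\Q_\ell)$; see \cite[Chapter 3]{Katz}. For a Tate curve it is $\mu_\ell$. We need the Eichler--Shimura congruence in the following form, where $\Fr$ is the $\ell$-th power Frobenius on $\cX(\overline\F_\ell)$.

\begin{theorem}[{\cite[V.1 and VI.6]{DR}, \cite[Chapter 3]{Katz}}]\label{thm-ES}
Let $\ell\nmid N$, and let $x=(E,\alpha)\in Y(\Qb_\ell)$ have reduction $\bar x\in\cX(\overline\F_\ell)$. Then the divisor $T_\ell x$ reduces to
$$\Fr(\bar x)+\ell\cdot\dia\ell\Fr^{-1}(\bar x).$$
If $E$ is not too supersingular, then the quotient of $x$ by the canonical subgroup reduces to $\Fr(\bar x)$.
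\end{theorem}

\section{Isogenous conjugates and supersingular primes}\label{sec-primes}

In this section $E/\Qb$ is an elliptic curve without CM. Call a prime \emph{exceptional} if it divides the degree of a cyclic isogeny between two Galois conjugates of $E$.

\begin{lemma}\label{lem-exceptional}
We have
$$\sum_{\ell\ \mathrm{exceptional}}\log\ell\ll\log\big(2+h(E)+[\Q(j(E)):\Q]\big).$$
\end{lemma}

\begin{proof}
Let $G$ be the open subgroup of those $\tau\in\Gal(\Qb/\Q)$ for which $\tau E$ is isogenous to $E$. For $\tau\in G$, let $k(\tau)$ be the least degree of an isogeny $E\to\tau E$. Since $\End(E)=\Z$, every isogeny $E\to\tau E$ has degree divisible by $k(\tau)$, and a cyclic one has degree exactly $k(\tau)$. So $\{\tau\in G:\ell\nmid k(\tau)\}$ is a subgroup of $G$, and it is proper when $\ell$ is exceptional. An exceptional prime therefore divides $k(\tau)$ on at least half of $G$, for the Haar measure. Averaging over $G$, the sum in the statement is at most $2\max_\tau\log k(\tau)$. Now apply Theorem \ref{thm-heights}(3) with $\delta\leq[\Q(j(E)):\Q]^2$.
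\end{proof}

For $\ell\geq 5$, let $t_\ell\in[0,1]$ be the proportion of the embeddings $\Q(j(E))\to\Qb_\ell$ under which $E$ becomes too supersingular. The next proof counts endomorphisms of the reductions of $E$ and compares the count with a height, in the manner of Charles \cite{Charles}.

\begin{lemma}\label{lem-supersingular}
For every $y\geq1$ we have
$$\sum_{5\leq\ell\leq y}t_\ell\,\frac{\log\ell}{\ell}\leq\frac{13}{24}\log y+O(1+h(E)).$$
\end{lemma}

\begin{proof}
Let $C$ run over the finite subgroups of $E(\Qb)$ that are not of the form $E[k]$, and put $\delta_C=j(E)-j(E/C)$. These numbers are non-zero because $E$ does not have CM. For an embedding $\iota\colon\Qb\to\Qb_\ell$, put
$$V(\iota)=\sum_C e^{-\#C/y}\max\{0,v(\iota\delta_C)\},$$
and let $V_\ell$ be the average of $V(\iota)$ over $\iota$. By \eqref{eq-isog}, the Weil height of $1/\delta_C$ is at most $\frac{13}2\log\#C+O(1+h(E))$. The curve $E$ has $\sigma(k)$ subgroups of order $k$, and
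$$\sum_{k\geq1}\sigma(k)e^{-k/y}\leq\frac{\pi^2y^2}{6},\qquad\sum_{k>y}\sigma(k)e^{-k/y}\log(k/y)\ll y^2.$$
Hence
\begin{equation}\label{eq-Vupper}
\sum_\ell V_\ell\log\ell\leq\frac{\pi^2y^2}{6}\Big(\frac{13}{2}\log y+O(1+h(E))\Big).
\end{equation}

Now let $5\leq\ell\leq y$, and suppose that $E$ is too supersingular under $\iota$, with reduction $\bar E$. Put $w=\frac12\#\Aut(\bar E)$. We claim that any too supersingular curve $E'$ with reduction isomorphic to $\bar E$ satisfies
\begin{equation}\label{eq-close}
v\big(j(E)-j(E')\big)\geq w\ell/(\ell+1).
\end{equation}
Indeed, modulo $\ell$ and up to a unit, the Hasse invariant of a good model is $c_4^ac_6^b\prod_i(j-j_i)$. Here $a,b\in\{0,1\}$, and the $j_i$ are fixed unramified lifts of the distinct supersingular invariants other than $0$ and $1728$. So on both curves, the same one of $j-j_i$, $c_6$, $c_4$ has valuation at least $\ell/(\ell+1)$, according as $w=1,2,3$. Since $j-1728=c_6^2/\Delta$ and $j=c_4^3/\Delta$, the claim follows.

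Let $\beta\in\End(\bar E)$ have degree prime to $\ell$, and assume $\beta\notin\Z\cdot\Aut(\bar E)$. The kernel of $\beta$ lifts to one of our subgroups $C$, and each $C$ obtained in this way comes from exactly $2w$ elements $\beta$. The curve $E/C$ reduces to $\bar E$. It is too supersingular, because an isogeny of degree prime to $\ell$ preserves the Hasse invariant. By \eqref{eq-close},
$$V(\iota)\geq\frac{\ell}{2(\ell+1)}\sum_\beta e^{-\deg(\beta)/y}.$$

The ring $\End(\bar E)$ is a maximal quaternion order of reduced discriminant $\ell$. With the quadratic form $\deg$, it is a lattice of covolume $\ell/4$ in Euclidean $4$-space. The Fourier transform of a Gaussian is positive, so Poisson summation shows that the sum over all $\beta\in\End(\bar E)$ is at least $4\pi^2y^2/\ell$. The elements of $\Z\cdot\Aut(\bar E)$ contribute $O(\sqrt y)$. The elements of degree divisible by $\ell$ form a sublattice whose non-zero vectors have length at least $\sqrt\ell$, so they contribute $O(y^2/\ell^2)$. Therefore
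$$V_\ell\geq t_\ell\,\frac{2\pi^2y^2}{\ell}\big(1-O(\ell^{-1/2})\big).$$
Substituting this in \eqref{eq-Vupper} proves the lemma.
\end{proof}

\section{An intersection pairing on the modular curve}\label{sec-pairing}

We keep the assumption $12\mid N$. Each component of $Y(\CC)$ is the quotient of the upper half-plane by $\Gamma(N)$, which acts freely. Fix a smooth convex function $\psi\colon\R\to\R_{\geq0}$ with $\psi(t)=0$ for $t\leq1$ and $\psi(t)=t-2$ for $t\geq3$. Let $x,y\in Y(\CC)$ lie in the same component, with lifts $\tau_x,\tau_y$ to the upper half-plane. We put
$$g_x(y)=\sum_{\gamma\in\Gamma(N)}\psi\left(-\log\left|\frac{\gamma\tau_y-\tau_x}{\gamma\tau_y-\overline{\tau_x}}\right|\right),$$
and we put $g_x=0$ on the other components. The function $g_x$ is non-negative and has compact support in $Y(\CC)$. It has a logarithmic pole at $x$, and it is smooth and subharmonic elsewhere.

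For a closed point $A$ of $Y$, put $g_A=\sum_{x\in A(\CC)}g_x$. Let $L_A$ be the line bundle on $\cX$ attached to the closure of $A$, with the metric $\|1\|=e^{-g_A}$. This metric is smooth, and $c_1(L_A)\geq0$. For closed points $A$ and $B$, we define $(A\cdot B)$ to be the arithmetic intersection number of $L_A$ and $L_B$:
\begin{equation}\label{eq-pairing}
(A\cdot B)=\adeg(L_A|_B)+\int_{X(\CC)}g_B\,c_1(L_A).
\end{equation}
This extends to a symmetric bilinear pairing on divisors on $Y$ with real coefficients. For effective divisors $A,B$ on $Y_{\Q_\ell}$ with no common point, let $i_\ell(A,B)$ be the $\Z_\ell$-length of the intersection of their closures in $\cX_{\Z_\ell}$. It is additive in $A$ and in $B$.

\begin{prop}\label{prop-formal}
The pairing has the following properties.
\begin{enumerate}
\item If $A$ and $B$ are effective integral divisors with no common point, then
$$(A\cdot B)\geq\sum_\ell i_\ell(A,B)\log\ell\geq0.$$
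\item We have $(\dia uA\cdot\dia uB)=(A\cdot B)$ for $u\in U$, and $(T_\ell A\cdot B)=(A\cdot T_\ell^tB)$ for $\ell\nmid N$.
\item If $Z$ is an effective real divisor whose points all have $j$-invariants of height at most $H$, then
$$(Z\cdot Z)\ll(\deg Z)^2(1+H)^2/m.$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) For distinct closed points we have
$$\adeg(L_A|_B)=\sum_\ell i_\ell(A,B)\log\ell+\sum_{y\in B(\CC)}g_A(y),$$
and $g_A$, $g_B$ and $c_1(L_A)$ are non-negative.

(2) The map $\dia u$ is an automorphism of $\cX$ and a hyperbolic isometry of $Y(\CC)$, which gives the first identity.

For the second, write $T_\ell=\pi_{2*}\pi_1^*$, where $\pi_1,\pi_2\colon X'\to X$ are the two degeneracy maps. The modular equation of level $\ell$ defines a subscheme of $\PP^1_\Z\times\PP^1_\Z$ that is finite over each factor. Its normalization in $X'$ is a model to which $\pi_1$ and $\pi_2$ extend as finite maps to $\cX$. In particular, pullback and pushforward preserve horizontal divisors. Over $Y(\CC)$ both maps are unramified coverings and local isometries, so the definition of $g_x$ gives $\pi_{2*}\pi_1^*g_A=g_{T_\ell A}$ and $\pi_{1*}\pi_2^*g_B=g_{T^t_\ell B}$. By the projection formula, both sides of the second identity equal the intersection number of $\pi_1^*L_A$ and $\pi_2^*L_B$.

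(3) Let $\xi$ be the pullback under $j$ of $\OO(1)$ with the Fubini--Study metric. Then $\xi^2=m/2$. On the upper half-plane, $c_1(\xi)$ is bounded by an absolute constant times the hyperbolic measure. Unfolding the sum that defines $g_x$, we get $\int g_x\,c_1(\xi)=O(1)$. Thus $0\leq\xi\cdot L_Z\ll(1+H)\deg Z$. Since $\xi^2>0$, the arithmetic Hodge index theorem (\cite{Fal84}, \cite{Hriljac}; see \cite[\S5]{Bost} for general metrics) gives $(Z\cdot Z)\,\xi^2\leq(\xi\cdot L_Z)^2$.
\end{proof}

\subsection{The self-intersection of a point}

The next estimate rests on the $p$-adic radius within which $N$-torsion points deform. It is the radius that appears in Fontaine's ramification bound \cite{Fontaine}.

\begin{prop}\label{prop-self}
Let $A$ be the closed point of $Y$ defined by a pair $(E,\alpha)$ over $\Qb$. Then
$$(A\cdot A)\geq-\big(\log N+2\hF(E)+O(\log\log N)\big)\deg A.$$
\end{prop}

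\begin{proof}
By \eqref{eq-pairing}, we have $(A\cdot A)\geq-\adeg(L_A^{-1}|_A)$. The generic fibre of $L_A^{-1}|_A$ is the cotangent line of $Y$ at $A$. The Kodaira--Spencer isomorphism (\cite[\S10.13]{KM}) identifies this line with $\omega_E^{\otimes2}$. So at each point $x$ of $A$ over $\CC$ or $\CC_p$ the line carries two norms: the norm $\|\cdot\|_A$ coming from $L_A^{-1}$, and the norm $\|\cdot\|_{\mathrm{Fal}}$ used to define the stable Faltings height. Its arithmetic degree for the second family of norms is $2\hF(E)\deg A$.

Put $r_p=|N|_p\,|p|_p^{1/(p-1)}$ if $p\mid N$, and $r_p=1$ if $p\nmid N$. Put $r_\infty=e^{-2}/\pi$. By \eqref{eq-few}, we have $-\sum_{p\leq\infty}\log r_p=\log N+O(\log\log N)$. It therefore suffices to show that
\begin{equation}\label{eq-norms}
\|\cdot\|_A\geq r_p\,\|\cdot\|_{\mathrm{Fal}}
\end{equation}
at every such point $x$.

\emph{Complex points.} Take the coordinate $w=(\tau-\tau_x)/(\tau-\overline{\tau_x})$. Near $x$ we have $g_A\geq-\log|w|-2$, so $\|dw\|_A\geq e^{-2}$. On $\CC/(\Z+\tau\Z)$, the form $d\tau$ corresponds to $\pm2\pi i\,(dz)^{\otimes 2}$, and $\|dz\|^2=\operatorname{Im}\tau$. So $\|dw\|_{\mathrm{Fal}}=\pi$, and \eqref{eq-norms} holds.

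\emph{$p$-adic points.} Let $O$ be the ring of integers of $\CC_p$. We first choose a deformation $\cE$ of $E$ with parameter $u$. If $E$ has good reduction, let $\cE/O[[u]]$ be the universal deformation of its smooth model. If $E$ is the Tate curve with parameter $q_0$, let $\cE$ be the Tate curve with parameter $q_0(1+u)$. In both cases $du$ corresponds to a generator of the integral structure on $\omega_E^{\otimes2}$, so $\|du\|_{\mathrm{Fal}}=1$.

Fix $r<r_p$ in $|\CC_p^\times|$, and let $R$ be the ring of power series that converge and are bounded by $1$ on the disc $|u|\leq r$. We claim that every $P\in E[N]$ extends to an $N$-torsion section of $\cE$ over $R[1/p]$. For the Tate curve this holds because $(1+u)^{1/N}\in R$. In the case of good reduction, use smoothness to lift $P$ to a section $\tilde P\in\cE(O[[u]])$. Then $N\tilde P$ lies in the formal group, with parameter $t\in uO[[u]]$, and $|t|\leq r$ on the disc. This point is divisible by $N$ in the formal group over $R$. If $p\nmid N$ this is clear. If $p\mid N$, then $\exp(N^{-1}\log t)$ converges, because $r/|N|_p<|p|_p^{1/(p-1)}$ (see \cite[IV.5.5 and IV.6.3]{SilA}). Subtracting this point from $\tilde P$ proves the claim.

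So $\alpha$ extends, and we obtain a morphism $\phi\colon\operatorname{Spec}R[1/p]\to Y$ with $\phi(0)=x$. Either $j(\cE)$ or $1/j(\cE)$ lies in $O[[u]]$. Since $r<1$, this function lies in $R$ and is constant modulo the maximal ideal $\mathfrak m$ of $O$. As $\cX$ is finite over $\PP^1_\Z$, the map $\phi$ extends to $\operatorname{Spec}R\to\cX$, and it sends the affine line $\operatorname{Spec}R/\mathfrak mR$ to a single point, namely the reduction of $x$.

Let $f$ be a local equation at that point for the closure of $A$. Then $\|df\|_A=1$. On the other hand $f\circ\phi\in R$, so Cauchy's inequality gives
$$\|df\|_{\mathrm{Fal}}=\left|\frac{d(f\circ\phi)}{du}(0)\right|\leq\frac1r.$$
Letting $r$ tend to $r_p$ proves \eqref{eq-norms}.
\end{proof}

\subsection{Intersections forced by Frobenius}

\begin{prop}\label{prop-frobenius}
Let $E/\Qb$ be an elliptic curve without CM. Let $D$ be a sum of distinct closed points of $Y$ whose $j$-invariants are conjugate to $j(E)$. Let $\ell\nmid N$ be a prime that is not exceptional. Then:
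\begin{enumerate}
\item We have $(D\cdot T_\ell D)=(D\cdot\dia\ell^{-1}T_\ell D)\geq\deg D\cdot\log\ell$.
\item If $\dia\ell D=D$, then $(D\cdot T_\ell D)\geq(2-t_\ell)\deg D\cdot\log\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\ell$ is not exceptional, $D$ and $T_\ell D$ have no common point. The equality in (1) is Proposition \ref{prop-formal}(2). By Proposition \ref{prop-formal}(1), it remains to bound $i_\ell(D,T_\ell D)$ from below.

Let $A$ and $B$ be effective divisors on $Y_{\Q_\ell}$ with no common point. Their reductions $\bar A$ and $\bar B$ are divisors on the smooth curve $\cX_{\F_\ell}$, and they are invariant under $\Fr$. If $\bar B\geq\bar A$, then the intersection of the closures of $A$ and $B$ contains the scheme $\bar A$. Thus
\begin{equation}\label{eq-length}
\bar B\geq\bar A\quad\Longrightarrow\quad i_\ell(A,B)\geq\deg A.
\end{equation}
By Theorem \ref{thm-ES}, the divisor $T_\ell A$ reduces to $\bar A+\ell\dia\ell\bar A$. Taking $A=D$ proves (1).

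For (2), write $D=D'+D''$ over $\Q_\ell$, where $D''$ consists of the too supersingular points. Then $\deg D''=t_\ell\deg D$ and $\dia\ell D'=D'$. Write $T_\ell D'=B_1+B_2$, where $B_1$ is the sum of the quotients by the canonical subgroups. Both $B_1$ and $B_2$ are defined over $\Q_\ell$, and Theorem \ref{thm-ES} gives $\bar B_1=\bar D'$ and $\bar B_2=\ell\bar D'$. By \eqref{eq-length},
\begin{align*}
i_\ell(D,T_\ell D)&\geq i_\ell(D',B_1)+i_\ell(D',B_2)+i_\ell(D'',T_\ell D'')\\
&\geq2\deg D'+\deg D''.\qedhere
\end{align*}
\end{proof}

\section{The index of the Galois image}\label{sec-index}

In this section we prove Theorem \ref{thm-index}. Let $I$ be the index of $G_{E,N}$, put $h=h(E)$, and let $0<\varepsilon<1/10$. It is enough to show that
\begin{equation}\label{eq-goal}
\log(I/d)\leq\sqrt2\log N+O(\varepsilon\log N+h)
\end{equation}
when $12\mid N$ and $N$ is large in terms of $\varepsilon$. Indeed, we always have $I\leq N^4$, and replacing $N$ by $12N$ does not decrease the index. We may also assume that $h\leq\log N$ and $I\geq2dN^{\sqrt2}$, since otherwise \eqref{eq-goal} is clear. In particular $d\leq N^4$. We absorb terms of size $O(\log\log N)$ into $O(\varepsilon\log N)$.

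\subsection{The divisor and the primes}

Let $A$ be the closed point of $Y$ defined by $E$ and a basis of $E[N]$. Then $\deg A\leq d\cdot\#G_{E,N}=2dm/I$. We distinguish two cases.
\begin{itemize}
\item[(a)] If the $U$-orbit of $A$ has at most $N^\varepsilon$ elements, let $D$ be the sum of these elements.
\item[(b)] Otherwise, let $D=A$.
\end{itemize}
Let $S$ be the stabilizer of $D$ in $U$. So $S=U$ in case (a), and $\#S\leq N^{1-\varepsilon}$ in case (b). Put
$$n=\deg D,\qquad\rho=m/n,\qquad Q=\rho^{1/2-\varepsilon}.$$
Then
\begin{equation}\label{eq-rho}
N\leq\frac{I}{2dN^\varepsilon}\leq\rho\leq N^4.
\end{equation}
Propositions \ref{prop-self} and \ref{prop-formal}(1), together with Theorem \ref{thm-heights}(1), give
\begin{equation}\label{eq-DD}
(D\cdot D)\geq-n\big(\log N+O(\varepsilon\log N+h)\big).
\end{equation}

Let $\mathcal P$ be the set of primes $\ell\leq Q$ that do not divide $N$ and are not exceptional. In case (b), we also remove from $\mathcal P$ the primes whose class lies in $S$. For $\ell\in\mathcal P$, put $w_\ell=2-t_\ell$ in case (a) and $w_\ell=\sqrt2$ in case (b).

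\begin{lemma}\label{lem-weights}
For $1\leq y\leq Q$ we have
$$\sum_{\ell\in\mathcal P,\ \ell\leq y}w_\ell\frac{\log\ell}{\ell}\geq\sqrt2\log y-O(\varepsilon\log N+h).$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem-exceptional} and \eqref{eq-few}, the primes that divide $N$ or are exceptional contribute $O(\log\log N)$ to $\sum(\log\ell)/\ell$. In case (a), the claim now follows from Lemma \ref{lem-supersingular}, because $2-\frac{13}{24}>\sqrt2$.

In case (b), let $\beta$ be the sum of $1/\ell$ over the primes $\ell\in(N^\varepsilon,Q]$ whose class lies in $S$, and put $r=\lceil1/\varepsilon\rceil$. A product of $r$ such primes is an integer in $(N,Q^r]$ whose class lies in $S$. Hence
$$\beta^r\leq r!\cdot\#S\sum_{1\leq i\leq Q^r}\frac1{iN}\leq r!\,N^{-\varepsilon}(1+r\log Q).$$
So $\beta\leq\varepsilon$ when $N$ is large. The primes up to $Q$ with class in $S$ therefore contribute at most $\varepsilon\log N+O(1)+\varepsilon\log Q=O(\varepsilon\log N)$ to $\sum(\log\ell)/\ell$.
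\end{proof}

\subsection{A combination of Hecke translates}

Let $\mathcal K$ be the set of squarefree integers $k\leq Q$ whose prime factors all lie in $\mathcal P$. For $k\in\mathcal K$ and $u\in U/S$, let $\mu_k(u)$ be the proportion of the divisors $b$ of $k$ for which $b^{-1}S=u$. Define
$$D_k=\sum_{u\in U/S}\sqrt{\mu_k(u)}\,\dia uD,\qquad Z=\sum_{k\in\mathcal K}\frac1k\,T_kD_k.$$
In case (a) we simply have $D_k=D$.

\begin{lemma}\label{lem-gram}
Let $k,k'\in\mathcal K$.
\begin{enumerate}
\item If $k\neq k'$, then $(T_kD_k\cdot T_{k'}D_{k'})\geq0$.
\item We have $(T_kD_k\cdot T_kD_k)\geq\sigma(k)\,(D\cdot D)$.
\item If $k'=k\ell$ with $\ell$ prime, then $(T_kD_k\cdot T_{k'}D_{k'})\geq\sigma(k)\,w_\ell\,n\log\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{prop-formal}(2), we have $(T_kD_k\cdot T_{k'}D_{k'})=(D_k\cdot T_k^tT_{k'}D_{k'})$. Each term of $T_k^tT_{k'}D_{k'}$ is obtained from a conjugate of $E$ by an isogeny of degree $kk'$. Such an isogeny is an integer times a cyclic isogeny whose degree has no exceptional prime factor. If this degree is greater than $1$, then the target is not a conjugate of $E$. By Proposition \ref{prop-formal}(1), terms of this kind pair non-negatively with $D_k$.

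When $k\neq k'$, the number $kk'$ is not a square, so all the terms are of this kind. This proves (1). Next, $T_k^tT_k$ is $\sigma(k)$ times the identity plus terms of this kind. So the left sides of (2) and (3) are at least $\sigma(k)(D_k\cdot D_k)$ and $\sigma(k)(D_k\cdot T_\ell D_{k\ell})$ respectively.

The divisors $\dia uD$ for $u\in U/S$ are pairwise disjoint, and $\sum_u\mu_k(u)=1$. Hence $(D_k\cdot D_k)\geq(D\cdot D)$, which proves (2).

In case (a), part (3) is now Proposition \ref{prop-frobenius}(2). In case (b), the classes $u$ and $\ell^{-1}u$ are distinct in $U/S$, and both $\mu_{k\ell}(u)$ and $\mu_{k\ell}(\ell^{-1}u)$ are at least $\frac12\mu_k(u)$. We keep only the corresponding terms, the others being non-negative, and obtain
\begin{align*}
(D_k\cdot T_\ell D_{k\ell})&\geq\sum_u\frac{\mu_k(u)}{\sqrt2}\Big((D\cdot T_\ell D)+(D\cdot\dia\ell^{-1}T_\ell D)\Big)\\
&\geq\sqrt2\,n\log\ell
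\end{align*}
by Proposition \ref{prop-frobenius}(1).
\end{proof}

\subsection{Proof of Theorem \ref{thm-index}}

We estimate $(Z\cdot Z)$ from both sides. Put $a(k)=\sigma(k)/k^2$ and $\Omega=\sum_{k\in\mathcal K}a(k)$. Since $1\in\mathcal K$, we have $\Omega\geq1$. By Lemma \ref{lem-gram},
\begin{equation}\label{eq-ZZ}
(Z\cdot Z)\geq\Omega\,(D\cdot D)+2n\sum_{k\in\mathcal K}a(k)\sum_{\substack{\ell\in\mathcal P,\ \ell\nmid k\\ \ell\leq Q/k}}w_\ell\frac{\log\ell}{\ell}.
\end{equation}
The inner sum is at least $\sqrt2\log(Q/k)-O(\varepsilon\log N+h)$. This follows from Lemma \ref{lem-weights}, with \eqref{eq-few} applied to the primes dividing $k$.

Writing $\log k=\sum_{\ell\mid k}\log\ell$ and using Mertens' estimate, we find
\begin{align*}
\sum_{k\in\mathcal K}a(k)\log k&\leq\sum_{k\in\mathcal K}a(k)\sum_{\ell\leq Q/k}\frac{(\ell+1)\log\ell}{\ell^2}\\
&=\sum_{k\in\mathcal K}a(k)\big(\log(Q/k)+O(1)\big).
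\end{align*}
Hence $2\sum_ka(k)\log(Q/k)\geq\Omega(\log Q-O(1))$. Together with \eqref{eq-DD} and \eqref{eq-ZZ}, this gives
\begin{equation}\label{eq-lower}
(Z\cdot Z)\geq n\,\Omega\big(\sqrt2\log Q-\log N-O(\varepsilon\log N+h)\big).
\end{equation}

On the other hand, $\deg D_k$ is at most $n$ times the number of divisors of $k$, so $\deg Z\ll_\varepsilon nQ^{1+\varepsilon}$. By \eqref{eq-isog}, the points of $Z$ have $j$-invariants of height $O(\log N)$. Proposition \ref{prop-formal}(3) gives
$$(Z\cdot Z)\ll_\varepsilon\frac{n^2Q^{2+2\varepsilon}(\log N)^2}{m}\leq n\,\rho^{-\varepsilon}(\log N)^2.$$
Since $\rho\geq N$, we have $(Z\cdot Z)\leq n$ when $N$ is large. Comparing with \eqref{eq-lower}, we get
$$\sqrt2\,\big(\tfrac12-\varepsilon\big)\log\rho\leq\log N+O(\varepsilon\log N+h).$$
By \eqref{eq-rho}, this implies \eqref{eq-goal}, and the theorem is proved. \qed

\section{Torsion subgroups and division fields}\label{sec-torsion}

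We begin with a form of the argument of Hindry and Silverman \cite{HS} that keeps track of the height. The archimedean estimate in its proof is due to Elkies (see the appendix of \cite{BaPe}). We include a short proof of it.

\begin{prop}\label{prop-HS}
There is an absolute constant $h_0\geq1$ with the following property. If $E/F$ is an elliptic curve with $h(E)\geq h_0$, and $\Gamma\subseteq E(F)$ is a finite subgroup, then
$$\#\Gamma\ll(d+s)\left(1+\frac{\log\#\Gamma}{h(E)}\right).$$
\end{prop}

\begin{proof}
For a place $v$ of $F$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$. Put $n_v=[F_v:\Q_v]$ and $J_v=\log\max\{1,|j(E)|_v\}$, so that $\sum_vn_vJ_v=d\,h(E)$.

Let $\lambda_v$ be the N\'eron local height, normalized as in \cite[Chapter VI]{SilB}. Then $\sum_vn_v\lambda_v(P)=0$ for every non-zero torsion point $P\in E(F)$. If $v$ is finite and $J_v=0$, then $\lambda_v\geq0$. At every other place we have $E(\CC_v)\cong\CC_v^\times/q^\Z$, where we take $|q|\leq e^{-\pi\sqrt3}$ if $v$ is infinite. The number $L_v=-\log|q|_v$ equals $J_v$ if $v$ is finite, and $J_v+O(1)$ if $v$ is infinite. In these coordinates,
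\begin{equation}\label{eq-neron}
\lambda_v(z)=\frac{L_v}{2}B_2\big(t_v(z)\big)+\sum_{i\in\Z}K(q^iz).
\end{equation}
Here $t_v(z)=\log|z|_v/\log|q|_v\in\R/\Z$, the function $B_2$ is the periodic extension of $t^2-t+\frac16$ from $[0,1]$, and $K(z)=K(1/z)=-\log|1-z|_v$ for $|z|_v\leq1$.

Let $\Gamma'\subseteq\Gamma$ be any subset with $k\geq 1$ elements, and let $\Lambda_v$ be the sum of $\lambda_v(P-P')$ over the ordered pairs of distinct points of $\Gamma'$. We claim that
\begin{equation}\label{eq-elkies}
\Lambda_v\geq\begin{cases}-kJ_v/12&\text{if $v$ is finite,}\\-k\big(J_v/12+\log k+O(1)\big)&\text{if $v$ is infinite.}\end{cases}
\end{equation}
The function $B_2$ has non-negative Fourier coefficients, so it is positive definite. At a finite place we have $K\geq0$, and the claim follows.

At an infinite place, put $\eta=1/k$ and
$$K_\eta(z)=\sum_{b\geq1}\frac1b\,e^{-b(\eta+|\log|z||)}\cos(b\arg z).$$
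This is a positive definite function on $\CC^\times$, and it equals $-\log|1-e^{-\eta}z|$ for $|z|\leq1$. For such $z$ we have $|1-z|\leq e^{\eta/2}|1-e^{-\eta}z|$, so $K\geq K_\eta-\eta/2$. For $|z|\leq1/2$ we also have $|K(z)-K_\eta(z)|\leq2\eta|z|$. Replacing $K$ by $K_\eta$ in \eqref{eq-neron} thus gives a positive definite function $\lambda'$ on $E(\CC)$ such that
$$\lambda_v\geq\lambda'-O(\eta)\qquad\text{and}\qquad\lambda'(0)=J_v/12+\log k+O(1).$$
The sum of $\lambda'(P-P')$ over all pairs in $\Gamma'$ is non-negative, and \eqref{eq-elkies} follows.

We now choose $\Gamma'$. The infinite places with $J_v<h_0/2$ contribute at most $d\,h(E)/2$ to $\sum n_vJ_v$, and at most $d+s$ places have $J_v>0$. So there is a place $w$, which is finite or satisfies $J_w\geq h_0/2$, such that
$$n_wJ_w\geq\frac{d\,h(E)}{2(d+s)}.$$
By the pigeonhole principle, some $\Gamma'\subseteq\Gamma$ with $k\geq\#\Gamma/8$ elements is mapped by $t_w$ into an arc of length $1/8$. We have $B_2(t)\geq1/18$ for $|t|\leq1/8$. The series in \eqref{eq-neron} is non-negative if $w$ is finite, and is at least $-O(1)$ if $w$ is infinite. So $\Lambda_w\geq k(k-1)J_w/40$, provided that $h_0$ is large enough. Using \eqref{eq-elkies} at the other places, we obtain
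$$0=\sum_vn_v\Lambda_v\geq\frac{k(k-1)\,d\,h(E)}{80(d+s)}-O\big(kd\,(h(E)+\log k)\big).$$
The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-torsion}}

Write $\Gamma\cong\Z/M\Z\times\Z/N\Z$ with $M\mid N$, and put $T=MN$. We may assume that $T\geq d$ and that $T$ is large in terms of $\theta$.

Choose a basis $P_1,P_2$ of $E[N]$ such that $\Gamma$ is generated by $P_1$ and $(N/M)P_2$. Every element of $G_{E,N}$ fixes $P_1$ and moves $P_2$ by an element of $E[N/M]$. So $\#G_{E,N}\leq(N/M)^2$. Since $\#\GL(2,\Z/N\Z)\gg N^3\varphi(N)$, the index $I$ of $G_{E,N}$ satisfies
$$I/d\gg T^2\varphi(N)/(Nd)\gg_\varepsilon T^{1-\varepsilon}.$$
As $N\leq T^\theta$, Theorem \ref{thm-index} gives
$$\kappa\,h(E)\geq\big(1-\varepsilon-(\sqrt2+\varepsilon)\theta\big)\log T-O_\varepsilon(1).$$
Because $\theta<1/\sqrt2$, we can choose $\varepsilon$ so that the coefficient of $\log T$ is positive. Then $h(E)\gg_\theta\log T$, and in particular $h(E)\geq h_0$. Proposition \ref{prop-HS} now gives $T\ll_\theta d+s$. \qed

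\subsection{Proof of Theorem \ref{thm-division}}

The field $F(E[N])$ has degree $d\cdot\#G_{E,N}$, and $j(E)$ has at most $s\cdot\#G_{E,N}$ poles in it. Applying Theorem \ref{thm-torsion} over this field, with $\Gamma=E[N]$ and $\theta=1/2$, proves (1). It also proves (2) for curves without CM.

Suppose that $E$ has CM by an order $\OO$ of an imaginary quadratic field $K$. The field $KF(E[N])$ contains $K(j(E))$ and the values of the Weber function on $E[N]$. By \cite[\S3]{LR}, these values generate an extension of $K(j(E))$ whose Galois group is the quotient of $(\OO/N\OO)^\times$ by the image of $\OO^\times$. Since $\#(\OO/N\OO)^\times\geq\varphi(N)^2$ and $\#\OO^\times\leq6$, we get $[F(E[N]):\Q]\geq\varphi(N)^2/6$. \qed

\subsection{Proof of Corollary \ref{cor-limsup}}

By Theorem \ref{thm-torsion}, we have $T_\theta(d)\leq\max\{C_\theta d,\,T_{\mathrm{CM}}(d)\}$. So \eqref{eq-CP} gives the upper bound.

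For the lower bound we follow \cite{CP2}, and check the condition on the exponent. Let $K=\Q(\sqrt{-3})$, let $E/K$ have CM by $\OO_K$, and let $\mathfrak a$ be the product of the prime ideals of $\OO_K$ of norm at most $x$, with $x$ large. Galois acts on $E[\mathfrak a]$ through $(\OO_K/\mathfrak a)^\times$. So there is a field $F\supseteq K$, of degree $d\leq\frac13\#(\OO_K/\mathfrak a)^\times$ over $\Q$, over which it acts through $\OO_K^\times=\Aut(E)$. After twisting $E$ over $F$, the group $\Gamma=E[\mathfrak a]$ is rational.

This group has order $\mathrm N\mathfrak a$ and exponent $\sqrt{3\,\mathrm N\mathfrak a}\leq(\mathrm N\mathfrak a)^\theta$. As $x\to\infty$ we have $d\to\infty$ by \cite{CP1}, and $\log\log\mathrm N\mathfrak a\sim\log x$. Mertens' theorem for $K$ gives
$$\frac{\#\Gamma}{d}\geq3\prod_{\mathrm N\mathfrak p\leq x}\Big(1-\frac1{\mathrm N\mathfrak p}\Big)^{-1}\sim\frac{e^\gamma\pi}{\sqrt3}\log x.$$
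Since $d\leq\mathrm N\mathfrak a$, the lower bound follows. \qed

\end{document}
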